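# The basis problem for spaces of holomorphic and smooth functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all open Riemann surfaces $R$ for which the Fréchet space $\mathcal O(R)$ has a Schauder basis. For a plane domain, a basis exists if and only if the irregular boundary points form an open and closed subset of the boundary. In particular, $\mathcal O(\mathbb D\setminus\{1-1/n:n\ge1\})$ has no basis. The same method gives solution spaces without bases for every elliptic operator with constant coefficients in at least two variables, and spaces $C^\infty(K)$ without bases. We also exhibit a $C^1$ arc $K$ for which $C^\infty(K)$ fails the bounded approximation property.

## 1. Introduction

Kruse [K, Section 6] transfers sequence space representations from scalar-valued to vector-valued function spaces, assuming that the scalar space has a Schauder basis. Among the main spaces in that paper are holomorphic functions, solutions of partial differential equations, and smooth functions. We address the underlying question: do such spaces have sequence space representations at all?

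### Previous results

Zobin and Mityagin [ZM] constructed nuclear Fréchet spaces without bases. Dubinsky [Du] and Vogt [V1] constructed examples without the bounded approximation property. These spaces, like Vogt's space of smooth functions with a special decay condition [V2], were built for the purpose. Domański and Vogt [DV] proved that the space of real analytic functions has no basis, but that space is not metrizable. A claim that certain natural restriction spaces have no basis [P] was disproved in [V3].

Zakharyuta [Z] characterized the plane domains for which $\mathcal O(\Omega)$ is isomorphic to
$$\mathcal O(\mathbb D),\qquad \mathcal O(\mathbb C),\qquad\text{or}\qquad \mathcal O(\mathbb D)\times\mathcal O(\mathbb C).\tag{1}$$
For a Stein manifold $M$ of dimension $n$, two further results are known.

* **[A]** $\mathcal O(M)\cong\mathcal O(\mathbb D^n)$ if and only if $M$ is hyperconvex, that is, has a negative plurisubharmonic exhaustion.
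* **[AKT]** $\mathcal O(M)\cong\mathcal O(\mathbb C^n)$ if and only if every plurisubharmonic function on $M$ that is bounded above is constant.

In all these cases there is a basis. Bases in spaces of analytic functions appear in a 1978 collection of unsolved problems [ZSS]. Aytuna and Djakov [AD, end of Section 4] state as open whether $\mathcal O(M)$ has a basis for every complex manifold $M$.

For smooth functions on compact sets, bases are known for certain sequences of intervals [G1], and for the Cantor set and certain convergent sequences [V3]. Goncharov [G2] proved that some Whitney spaces have no basis consisting of polynomials.

### New results

Let $R$ be a connected noncompact Riemann surface. A *core* is the closure $L$ of a smoothly bounded, relatively compact domain such that $R\setminus L$ has no relatively compact component. The finitely many components of $R\setminus L$ are the *ends* of $L$. Fix an exhaustion of $R$ by cores with $K_n\subset\operatorname{int}K_{n+1}$.

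For an end $U$ and large $n$, let $h_n$ be harmonic on $U\cap\operatorname{int}K_n$, with boundary values $1$ on $\partial U$ and $0$ on $U\cap\partial K_n$. These functions increase to a harmonic function $h_U$, with $0<h_U\le1$. The end is *parabolic* if $h_U\equiv1$. It is *regular* if $h_U$ tends to $0$ at infinity in $R$.

**Theorem A.** *The following are equivalent.*

1. *$\mathcal O(R)$ has a Schauder basis.*
2. *$\mathcal O(R)$ is isomorphic to a complemented subspace of a Fréchet space with an unconditional basis.*
3. *$R$ has a core each of whose ends is parabolic or regular.*
4. *$\mathcal O(R)$ is isomorphic to one of the three spaces in (1).*

Below, boundaries are taken in the Riemann sphere and regularity refers to the Dirichlet problem. If the boundary is polar, all its points count as irregular.

**Corollary.** *For a domain $\Omega\subsetneq\widehat{\mathbb C}$, the space $\mathcal O(\Omega)$ has a basis if and only if the set of irregular boundary points is open and closed in $\partial\Omega$.*

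For example, there is no basis when $\Omega=\mathbb D\setminus\{1-1/n:n\ge 1\}$. Since $\mathcal O(\Omega)$ is complemented in $\mathcal O(\Omega\times\mathbb D^{n-1})$, every $\mathbb C^n$ contains a bounded domain of holomorphy whose space of holomorphic functions has no basis. Likewise, for a nonzero Fréchet space $F$, the space $\mathcal O(\Omega,F)$ has no unconditional basis.

**Theorem B.** *Let $P(\partial)$ be an elliptic operator of positive order with constant coefficients on $\mathbb R^d$, $d\ge2$. Let $\Omega$ be the open unit ball with an infinite, discrete, relatively closed subset removed. Then*
$$\mathcal N_P(\Omega)=\{f\in C^\infty(\Omega):P(\partial)f=0\}$$
*has no basis.*

For compact $K\subset\mathbb R^d$, let $C^\infty(K)=C^\infty(\mathbb R^d)|_K$, with the quotient topology. For the sets used below, restrictions determine all derivatives on $K$, so this is also the space of Whitney jets.

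**Theorem C.**

*(a) There is a compact $K\subset\mathbb R$, consisting of a point and a sequence of intervals, for which $C^\infty(K)$ has no basis. The same holds for the closure of a plane Jordan domain whose boundary is smooth except at one point.*

*(b) There is a $C^1$ arc $K\subset\mathbb R^2$ for which $C^\infty(K)$ fails the bounded approximation property.*

The proofs show that the spaces in Theorems B and C(a) are not even complemented in a Fréchet space with an unconditional basis.

Testing norm inequalities on the terms of an absolute expansion is an idea familiar from [ZM] and [DV]. Deriving dual interpolation inequalities from $L^2$ estimates follows [A, AS]. The main new ingredient is that an end which is neither regular nor parabolic gives a *nonconvex* estimate for point evaluations, condition (B3) below. This estimate is incompatible with an absolute expansion.

## 2. An obstruction to bases

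Let $E$ be a nuclear Fréchet space with an increasing fundamental sequence of norms $(\|\cdot\|_p)_{p\ge0}$. Put
$$\|\ell\|_p^*=\sup\{|\ell(f)|:\|f\|_p\le1\}.$$
We say that $E$ has an *unconditional expansion* if there are $e_i\in E$ and $\ell_i\in E'$ such that $f=\sum_i\ell_i(f)e_i$ unconditionally for every $f\in E$.

A basis of $E$ gives such an expansion, by the Dynin–Mityagin theorem [MV, 28.12]. If $E$ is complemented in a space with an unconditional expansion, applying the projection gives one for $E$.

**Lemma 2.1.** *Suppose $E$ has an unconditional expansion. There are an increasing function $\sigma:\mathbb N_0\to\mathbb N_0$ and constants $C_m$ with the following property. For all $m$, $f\in E$ and $\Lambda\in E'$, there are $e\in E$ and $\ell\in E'$ such that*
$$|\Lambda(f)|\le C_m|\ell(f)|\,|\Lambda(e)|,\tag{2}$$
$$|\ell(g)|\,\|e\|_p\le\|g\|_{\sigma(p)}\qquad(g\in E,\ 0\le p\le m).\tag{3}$$

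*Proof.* Unconditionally convergent series in $E$ converge absolutely [S, IV.10.7]. Thus $T_pg=(\ell_i(g)\|e_i\|_p)_i$ maps $E$ into $\ell^1$. It is continuous by the closed graph theorem.

Every continuous linear map from a nuclear space to a Banach space is nuclear [S, III.7.2]. Hence, for some $\sigma(p)$,
$$T_pg=\sum_\nu x_\nu'(g)y_\nu,\qquad |x'_\nu(g)|\le\|g\|_{\sigma(p)},\qquad\sum_\nu\|y_\nu\|_{\ell^1}<\infty .$$
We may take $\sigma$ increasing. The numbers $c_{p,i}=\sum_\nu|y_\nu(i)|$ are summable in $i$ and satisfy
$$|\ell_i(g)|\,\|e_i\|_p\le c_{p,i}\|g\|_{\sigma(p)}.$$

Put $t_i=2^{-i}+\sum_{p\le m}c_{p,i}$ and $C_m=\sum_it_i$. Since $|\Lambda(f)|\le\sum_i|\ell_i(f)\Lambda(e_i)|$, some $i$ satisfies
$$|\ell_i(f)\Lambda(e_i)|\ge t_i|\Lambda(f)|/C_m.$$
Take $e=e_i$ and $\ell=\ell_i/t_i$. ∎

**Proposition 2.2.** *Suppose that for every $q$ there are $\theta\in(0,1)$ and $k$ such that, for every $r$, there are a set $B\subset E$, a functional $\Lambda\in E'$ and an index $m$ with the following properties.*

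**(B1)** *$\sup_{f\in B}\|f\|_r<\infty$ and $\sup_{f\in B}|\Lambda(f)|=\infty$.*

**(B2)** *For every $n\ge q$ there is $C$ such that*
$$|\ell(f)|\le C(\|\ell\|_q^*)^{1-\theta}(\|\ell\|_n^*)^\theta\qquad(f\in B,\ \|\ell\|_q^*<\infty).$$

**(B3)** *There is $C$ such that*
$$|\Lambda(e)|\le C\max\{\|e\|_k,\ \|e\|_0^{1-\theta}\|e\|_m^\theta\}\qquad(e\in E).$$

*Then $E$ has no unconditional expansion.*

*Proof.* Otherwise take $\sigma$ from Lemma 2.1. Use the hypothesis with $q=\sigma(0)$, then $r=\sigma(k)$, then $n=\sigma(m)$.

For $f\in B$ with $\Lambda(f)\ne0$, apply the lemma with index $\max(k,m)$. Then $e\ne0$, and (3) gives $\|\ell\|_{\sigma(p)}^*\le1/\|e\|_p$ for $p=0,k,m$. By (B1) and (B2),
$$|\ell(f)|\le C\min\Big\{\frac1{\|e\|_k},\ \frac1{\|e\|_0^{1-\theta}\|e\|_m^\theta}\Big\},$$
with $C$ independent of $f$. Now (2) and (B3) show that $\Lambda$ is bounded on $B$, contradicting (B1). ∎

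We will check (B3) as follows. Normalize $\|e\|_k=1$ and write
$$A=-\log\|e\|_0\ge0,\qquad M=\log\|e\|_m.$$
It suffices to prove, with constants $C$ and $\lambda\in(0,1]$ independent of $e$, that
$$\log|\Lambda(e)|\le C+\lambda(\theta M-A).\tag{4}$$
Indeed, $\lambda(\theta M-A)\le\max\{0,\theta M-(1-\theta)A\}$.

## 3. Riemann surfaces

The space $\mathcal O(R)$ is nuclear, with norms $\|f\|_p=\max_{K_p}|f|$. Its topology is also that of $L^2_{\rm loc}$. We use two standard facts.

**Runge's theorem** [F, §25]. If $L$ is a core and $\zeta\notin L$, there is $g\in\mathcal O(R)$ with $\max_L|g|<1<|g(\zeta)|$.

**Hörmander's estimate** [De, VIII.6]. Choose a nowhere vanishing holomorphic $1$-form $\eta$ and a smooth strictly subharmonic function $\psi$ on $R$. Put $d\mu=e^{-\psi}\,i\eta\wedge\bar\eta$, and measure $(0,1)$-forms in the metric $i\partial\bar\partial\psi$. For every continuous subharmonic $\varphi$ and every smooth compactly supported $(0,1)$-form $\alpha$, there is a smooth $u$ with
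$$\bar\partial u=\alpha,\qquad\int_R|u|^2e^{-\varphi}d\mu\le C\int_R|\alpha|^2e^{-\varphi}d\mu.\tag{5}$$
The constant does not depend on $\varphi$ or $\alpha$.

In Theorem A, the implication 4⇒1 follows from Taylor expansion, and 1⇒2 from the Dynin–Mityagin theorem.

### 3.1. Proof of 2⇒3

Suppose condition 3 fails. We verify the hypothesis of Proposition 2.2.

**Choices depending on $q$.** The core $K_{q+1}$ has an end $U$ that is neither parabolic nor regular. For $h=h_U$ we therefore have $0<h<1$ on $U$ and
$$c:=\lim_{p\to\infty}\ \sup_{U\setminus K_p}h>0.$$
Let $\omega=1-h$ on $U$ and $\omega=0$ elsewhere. This is a continuous subharmonic function on $R$, with $0\le\omega<1$.

Choose a smooth $\chi:R\to[0,1]$ equal to $1$ on $K_{q+2}\cup(R\setminus U)$ and to $0$ on $U\setminus K_{q+3}$. Then $Z=\operatorname{supp}d\chi$ is a compact subset of $U\cap K_{q+3}$. Set
$$\theta=\min_Z\omega\in(0,1).$$

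By the two-constants theorem there is $\gamma\in(0,1)$ with
$$\|e\|_{q+1}\le\|e\|_0^\gamma\,\|e\|_{q+2}^{1-\gamma}\qquad(e\in\mathcal O(R)).\tag{6}$$
Put $\delta=c\gamma\theta/8$. Choose $p\ge q+2$ such that $h\le(1+\delta)c$ on $U\setminus\operatorname{int}K_p$. Finally, choose $k>p$ such that
$$h_k\ge h/2\quad\text{on the compact set }\Gamma=U\cap\partial K_p.$$

**Choices depending on $r$.** Put $s=\max(r,k)+1$. Choose $\zeta\in U\setminus K_s$ with $h(\zeta)>(1-\delta)c$. Then choose $m>s$ with
$$\zeta\in\operatorname{int}K_m,\qquad h_m(\zeta)>(1-\delta)c.$$
Define
$$\Lambda(f)=f(\zeta),\qquad B=\Big\{f\in\mathcal O(R):\int_{K_s\cup(R\setminus U)}|f|^2d\mu\le1\Big\}.$$

**Verification of (B1).** The set $B$ is bounded in $\|\cdot\|_r$, since $K_r\subset\operatorname{int}K_s$.

Take $g\in\mathcal O(R)$ with $\|g\|_s<1<|g(\zeta)|$. By (5) with $\varphi=0$, there are solutions of $\bar\partial u_j=g^j\bar\partial\chi$ with $u_j\to0$ in $L^2(\mu)$. The functions
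$$f_j=(1-\chi)g^j+u_j$$
are holomorphic and belong to $B$ for large $j$. The $u_j$ are holomorphic on a fixed neighbourhood of $\zeta$, so $u_j(\zeta)\to0$. Since $\chi(\zeta)=0$, we get $|f_j(\zeta)|\to\infty$.

**Verification of (B2).** Let $f\in B$ and $t\ge0$. By (5) with $\varphi=2t\omega$, there is $u$ with
$$\bar\partial u=f\bar\partial\chi,\qquad\int_R|u|^2e^{-2t\omega}d\mu\le Ce^{-2t\theta}.$$
Write $f=g_1+g_2$, where
$$g_1=(1-\chi)f+u,\qquad g_2=\chi f-u.$$
Both functions are holomorphic on $R$.

On $K_{q+1}$ we have $g_1=u$ and $\omega=0$. Hence $\|g_1\|_q\le Ce^{-t\theta}$. Since $\|\chi f\|_{L^2(\mu)}\le1$ and $\omega\le1$, we also have $\|g_2\|_{L^2(\mu)}\le Ce^{t(1-\theta)}$. Consequently, for $n\ge q$,
$$|\ell(f)|\le C(n)\big(e^{-t\theta}\|\ell\|_q^*+e^{t(1-\theta)}\|\ell\|_n^*\big).$$
For $\ell\ne0$, choose $e^t=\|\ell\|_q^*/\|\ell\|_n^*\ge1$. This gives (B2).

**Verification of (B3).** Let $\|e\|_k=1$, put $v=\log|e|$, and define $A$ and $M$ as in (4). Both are nonnegative.

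By (6), $v\le-\gamma A$ on $\partial U$. Since $v\le0$ on $K_k$, the maximum principle gives $v\le-\gamma Ah_k$ on $U\cap K_k$. In particular,
$$v\le-\tfrac12\gamma Ah\le-\tfrac12\gamma Ah_m\quad\text{on }\Gamma.$$

On $U\cap(\operatorname{int}K_m\setminus K_p)$, compare $v$ with the harmonic function
$$H=-\tfrac12\gamma Ah_m+M\Big(1-\frac{h_m}{(1+\delta)c}\Big).$$
On $\Gamma$ the second term is nonnegative, so $v\le H$. On $U\cap\partial K_m$ we have $v\le M=H$. These two sets make up the boundary. Therefore
$$v(\zeta)\le-\tfrac12\gamma(1-\delta)cA+\frac{2\delta}{1+\delta}M\le\frac{c\gamma}{4}(\theta M-A).$$
This is (4). By Proposition 2.2, $\mathcal O(R)$ has no unconditional expansion, so condition 2 fails. ∎

### 3.2. Proof of 3⇒4

Let $U_1,\dots,U_N$ be the ends of a core as in condition 3. Attach a disc along an annular neighbourhood of each boundary curve of $U_j$. This gives an open Riemann surface $R_j\supset\overline{U_j}$ with $R_j\setminus U_j$ compact.

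If $U_j$ is regular, then $-h_{U_j}$, extended by $-1$, is a negative subharmonic exhaustion of $R_j$. Hence $\mathcal O(R_j)\cong\mathcal O(\mathbb D)$ by [A].

If $U_j$ is parabolic, let $u$ be subharmonic and bounded above on $R_j$. Put $b=\max_{R_j\setminus U_j}u$. Then
$$u\le b+(\sup u-b)(1-h_n)\quad\text{on }U_j\cap K_n.$$
Letting $n\to\infty$ shows that $u$ attains its maximum, so it is constant. Hence $\mathcal O(R_j)\cong\mathcal O(\mathbb C)$ by [AKT].

Splitting Taylor series into even and odd parts shows that $\mathcal O(\mathbb D)$ and $\mathcal O(\mathbb C)$ are isomorphic to their squares. Thus $F=\prod_j\mathcal O(R_j)$ is isomorphic to a space in (1). It remains to show that $\mathcal O(R)\cong F$.

Choose smooth $\chi_j$ supported in $U_j$ and equal to $1$ on $U_j$ outside a compact subset of $R$. Regard $\chi_j$ as a function on both $R$ and $R_j$. Let $G$ and $G_j$ be the linear operators giving the minimal $L^2$ solutions in (5), with $\varphi=0$, on $R$ and $R_j$. Define
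$$S_j:\mathcal O(R)\to\mathcal O(R_j),\qquad S_jf=\chi_jf-G_j(f\bar\partial\chi_j),$$
$$T_j:\mathcal O(R_j)\to\mathcal O(R),\qquad T_jg=\chi_jg-G(g\bar\partial\chi_j).$$
These give continuous maps $S:\mathcal O(R)\to F$ and $T:F\to\mathcal O(R)$.

Call a linear map into $L^2_{\rm loc}$ *bounded* if it sends some zero neighbourhood to a bounded set. The correction terms above are bounded. So is multiplication by a smooth compactly supported function. Modulo bounded maps, $TS$ is multiplication by $\sum_j\chi_j^2$, and $S_iT_j$ is multiplication by $\chi_i\chi_j$.

Now $1-\sum_j\chi_j^2$ has compact support in $R$, $1-\chi_j^2$ has compact support in $R_j$, and $\chi_i\chi_j=0$ for $i\ne j$. Thus $TS-I$ and $ST-I$ are bounded, hence compact by Montel's theorem.

A compact perturbation of the identity on a Fréchet space is Fredholm [W]. Hence $S$ has finite-dimensional kernel and closed range of finite codimension. Shifting Taylor coefficients gives $F\cong F\times\mathbb C$. Since closed subspaces of equal finite codimension are isomorphic, $\operatorname{ran}S\cong F$. Therefore
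$$\mathcal O(R)\cong\ker S\times\operatorname{ran}S\cong F.$$
This proves Theorem A. ∎

### 3.3. Proof of the Corollary

We use standard plane potential theory [R, Chapter 4]. The complement in $\widehat{\mathbb C}$ of a core of $\Omega$ consists of finitely many Jordan domains $D_j$. The ends are $U_j=D_j\cap\Omega$. The sets $X_j=D_j\cap\partial\Omega$ partition $\partial\Omega$ into open and closed sets, and $1-h_{U_j}$ is the harmonic measure of $X_j$ in $U_j$.

By the barrier criterion, $U_j$ is regular exactly when every point of $X_j$ is regular. It is parabolic exactly when $X_j$ is polar. By Kellogg's theorem, this happens exactly when every point of $X_j$ is irregular. So condition 3 implies that the irregular set is open and closed.

Conversely, suppose the irregular and regular sets are both compact. Choose disjoint open neighbourhoods $V_0,V_1$ of them, and a core containing the compact set $\Omega\setminus(V_0\cup V_1)$. Each end lies in $V_0$ or in $V_1$, so it is parabolic or regular. ∎

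## 4. Elliptic equations

Write $\|u\|_L=\sup_L|u|$. We use the following standard facts about elliptic operators with constant coefficients; see [H, §§4.4, 8.6].

There is a fundamental solution $\Phi$ of $P(\partial)$, analytic off $0$. The space $\mathcal N_P(\Omega)$ is nuclear, and its topology is that of locally uniform convergence. Bounded solutions on an open set $V$ extend holomorphically to a fixed complex neighbourhood of any compact $L\subset V$, with bound $C\|u\|_V$. Cauchy's estimates therefore give
$$\|\partial^\alpha u\|_L\le C^{|\alpha|+1}\alpha!\,\|u\|_V.\tag{7}$$
If $V$ is connected and $L_0\subset V$ is a closed ball, the two-constants theorem gives $\gamma\in(0,1)$ and $C$ such that
$$\|u\|_L\le C\|u\|_{L_0}^\gamma\|u\|_V^{1-\gamma}.\tag{8}$$
Here one uses that a real ball is not pluripolar. The same facts hold for $P(-\partial)$.

**Lemma 4.1.** *Let $P(-\partial)u=0$ near $0$. There are $C>1$, $t_0\in(0,1]$ and solutions $u_j$ on $\mathbb R^d$, $j\ge0$, such that*
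$$|u_j(x)|\le C^{j+1}\quad(|x|\le1),\qquad |u(x)-u_j(x)|\le C^{j+1}|x|^j\quad(|x|\le t_0).$$

*Proof.* Let $\kappa$ be the order of $P$. By ellipticity, the equation can be written
$$\partial_d^\kappa u=\sum_{|\beta|\le\kappa,\ \beta_d<\kappa}b_\beta\partial^\beta u.$$
Fix $j$. For $\alpha_d<\kappa$, put $c_\alpha=\partial^\alpha u(0)$ if $|\alpha|<j$, and $c_\alpha=0$ otherwise. Define the remaining coefficients by
$$c_{\alpha+(0,\dots,0,\kappa)}=\sum_\beta b_\beta c_{\alpha+\beta}.$$

Put $b=1+\sum|b_\beta|$, and choose $C_0\ge1$ with $|\partial^\alpha u(0)|\le C_0^{|\alpha|+1}|\alpha|!$. Induction on $\alpha_d$ gives
$$c_\alpha=\partial^\alpha u(0)\quad(|\alpha|<j),\qquad |c_\alpha|\le C_0^{j}\,b^{\alpha_d}\min(|\alpha|,j)!\quad(\text{all }\alpha).$$
Thus $u_j(z)=\sum c_\alpha z^\alpha/\alpha!$ is an entire solution. On the complex unit ball,
$$|u_j|\le C_0^j\sum_{n\ge0}(bd)^n\frac{\min(n,j)!}{n!}\le(C_0bd)^j(j+e^{bd}).$$
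This proves the first estimate. The second follows from the Schwarz lemma on a fixed complex ball, because $u-u_j$ vanishes to order at least $j$ at $0$. ∎

**Lemma 4.2.** *Suppose $\{0<|x-a|\le3\rho\}\subset\Omega$, with $\rho\le1/2$. Put $S=\{\rho/2\le|x-a|\le3\rho\}$. If $0<|\zeta-a|<\rho$ and $0<\varepsilon<1$, there are a compact $S'\subset\Omega$ and a constant $C'$ such that*
$$|e(\zeta)|\le C'\|e\|_S^{1-\varepsilon}\|e\|_{S'}^\varepsilon\qquad(e\in\mathcal N_P(\Omega)).$$

*Proof.* Translate so that $a=0$. Apply Lemma 4.1 to $u(x)=\Phi(\zeta-x)$, obtaining $C$, $t_0$ and $u_j$. Choose $t>0$ with
$$2t<\min\{|\zeta|,t_0,C^{-1/\varepsilon}\},$$
and put $S'=\{t/2\le|x|\le3\rho\}$. Let $\chi$ be smooth, supported in $\{t\le|x|\le2\rho\}$, and equal to $1$ on $\{2t\le|x|\le\rho\}$.

The function $P(\partial)(\chi e)$ is supported in the shells $\{t\le|x|\le2t\}$ and $\{\rho\le|x|\le2\rho\}$. Since $P(-\partial)u_j=0$,
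$$e(\zeta)=\int u\,P(\partial)(\chi e)\,dx=\int(u-u_j)\,P(\partial)(\chi e)\,dx.$$
Estimate the two shells separately, using (7) and Lemma 4.1. With $C_1$ independent of $e$ and $j$, we obtain
$$|e(\zeta)|\le C_1\big(C^j\|e\|_S+C^{j(1-1/\varepsilon)}\|e\|_{S'}\big).$$
For $e\ne0$, analyticity gives $\|e\|_S>0$. Choose $j\ge0$ with $C^j\le(\|e\|_{S'}/\|e\|_S)^\varepsilon<C^{j+1}$. The result follows. ∎

**Proof of Theorem B.** Use the supremum norms on a compact exhaustion $(K_p)$ of the connected set $\Omega$, with $K_0$ a closed ball. We apply Proposition 2.2.

Given $q$, choose $\rho_1<1$ with $K_q\subset\{|x|<\rho_1\}$. The connected shell $W=\{\rho_1<|x|<3\}$ contains a removed point $a$. Choose closed balls $L,L_0\subset W$, with $L$ centred at $a$ and $L_0$ outside the closed unit ball. Let $\theta$ be the exponent in (8) for $P(-\partial)$ and these sets.

Choose $\rho$ and $S$ as in Lemma 4.2. Choose $k$ so that $K_k$ contains a connected open neighbourhood of $S\cup K_0$. By (8), for some $\gamma\in(0,1)$,
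$$\|e\|_S\le C\|e\|_0^\gamma\|e\|_k^{1-\gamma}\qquad(e\in\mathcal N_P(\Omega)).\tag{9}$$

The functions $f_\alpha=(\partial^\alpha\Phi)(\cdot-a)/\alpha!$ belong to $\mathcal N_P(\Omega)$. A functional $\ell$ with $\|\ell\|_q^*<\infty$ is represented by a measure $\nu$ on $K_q$ of total variation $\|\ell\|_q^*$. Its potential
$$\hat\ell(z)=\int\Phi(x-z)\,d\nu(x)$$
solves $P(-\partial)\hat\ell=0$ on $W$, and $\|\hat\ell\|_W\le C\|\ell\|_q^*$.

For $z\in L_0$, the functions $\Phi(\cdot-z)$ are uniformly bounded solutions on $\Omega$. Hence $\|\hat\ell\|_{L_0}\le C\|\ell\|_n^*$ for every $n$. By (8) and then (7),
$$|\ell(f_\alpha)|=\frac{|\partial^\alpha\hat\ell(a)|}{\alpha!}\le C_2^{|\alpha|+1}(\|\ell\|_q^*)^{1-\theta}(\|\ell\|_n^*)^\theta,$$
with $C_2$ independent of $n$.

Given $r$, estimate (7) also gives $\|f_\alpha\|_r\le C_3^{|\alpha|+1}$. For sufficiently small $\delta>0$, the set
$$B=\{\delta^{|\alpha|}f_\alpha:\alpha\in\mathbb N_0^d\}$$
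is therefore bounded in $\|\cdot\|_r$ and satisfies (B2). Choose $\zeta$ with $0<|\zeta-a|<\min(\delta,\rho)$, and put $\Lambda(f)=f(\zeta)$.

Suppose $\Lambda$ were bounded on $B$. Then the Taylor series of $\Phi$ at $\zeta-a$ would converge on the open cube of half-side $\delta$, which contains $0$. Its sum $\Psi$ would solve $P(\partial)\Psi=0$ and agree with $\Phi$ on the connected punctured cube. Thus $\Phi-\Psi=Q(\partial)\delta_0$ for a polynomial $Q$. Applying $P(\partial)$ gives $PQ=1$, which is impossible. This proves (B1).

Finally, apply Lemma 4.2 with $\varepsilon=\gamma\theta/2$, and choose $K_m\supset S'$. For $\|e\|_k=1$, estimate (9) gives
$$\log|e(\zeta)|\le C-(1-\varepsilon)\gamma A+\varepsilon M\le C+\frac\gamma2(\theta M-A).$$
This is (4), so (B3) holds. ∎

## 5. Smooth functions

The nuclear Fréchet space $C^\infty(K)$ has the norms
$$\|f\|_p=\inf\{\|F\|_{C^p}:F\in C_c^\infty(\mathbb R^d),\ F|_K=f\},\qquad \|F\|_{C^p}=\max_{|\alpha|\le p}\sup|\partial^\alpha F|.$$
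Fix $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and put $\chi_t(x)=\chi(x/t)$.

### 5.1. Proof of Theorem C(a)

For $n\ge2$ put
$$r_n=2^{-n},\qquad\delta_n=r_n^{\,n},\qquad a_n=\delta_n^{\,n},\qquad b_n=a_n^{\,n}.$$
On the line, take
$$K=\{0\}\cup\bigcup_{n\ge2}\big([r_n,r_n+a_n]\cup[r_n+\delta_n,r_n+\delta_n+b_n]\big).$$

In the plane, take the closure of $\{(x,y):0<x<1,\ |y|<\phi(x)\}$. Here $\phi$ is smooth and positive on $(0,1)$, tends to $0$ at $0$, equals $\sqrt{1-x}$ near $1$, and satisfies
$$\phi(x)=a_n\ \text{ if }|x-r_n|\le a_n,\qquad\phi(x)=b_n\ \text{ if }2a_n\le|x-r_n|\le r_n/4.$$
Such a function exists because the intervals $[3r_n/4,5r_n/4]$ are disjoint.

In either case, suppose there is an unconditional expansion. With $\sigma$ from Lemma 2.1, put
$$p=\sigma(0)+1,\qquad N=\sigma(p)+1,\qquad m=N+p+1.$$
Let $n$ be large, omit the subscript $n$, and write $\tau=x-r$. All constants below are independent of $n$.

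On the line, set
$$F=\tau^N(\tau-\delta)^p\chi_{r/8}(\tau),\qquad F_1=F\chi_a(\tau),\qquad F_2=F\chi_b(\tau-\delta),$$
and $\Lambda(g)=g^{(p)}(r+\delta)$. In the plane, set
$$F=\tau^Ny^p\chi_{r/8}(\tau)\chi(y),\qquad F_1=F\chi_{2a}(\tau),\qquad F_2=(F-F_1)\chi_b(y),$$
and $\Lambda(g)=\partial_y^pg(r+\delta,0)$.

Let $f,f_1,f_2$ be the restrictions to $K$. In both cases,
$$f=f_1+f_2,\qquad\|\Lambda\|_p^*\le1,\qquad\Lambda(f)=p!\,\delta^N.$$
Since $N>\sigma(p)$ and $p>\sigma(0)$, the Leibniz rule gives, for large $n$,
$$\|f\|_{\sigma(m)}\le Cr^{-\sigma(m)},\qquad\|f_1\|_{\sigma(p)}\le Ca,\qquad\|f_2\|_{\sigma(0)}\le Cba^{-\sigma(0)}\le a^m.$$

Apply Lemma 2.1 and put $g=\ell(f)e$. Then
$$\delta^N\le C|\Lambda(g)|,\qquad\|g\|_m\le Cr^{-\sigma(m)}.\tag{10}$$
At least one of the following cases occurs.

*Case 1: $|\ell(f)|\le2|\ell(f_1)|$.* By (3), $|\Lambda(g)|\le\|g\|_p\le Ca$.

*Case 2: $|\ell(f)|\le2|\ell(f_2)|$.* By (3), $|g|\le2a^m$ on $K$. Put $D=r^{-\sigma(m)}$ and choose an extension $G$ of $g$ with $\|G\|_{C^m}\le CD$.

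Move the origin to $r$, respectively $(r,0)$. Then $K$ contains the cube $[0,a]^d$, where $d=1$ or $2$. Let $T=\sum_{|\alpha|<m}c_\alpha z^\alpha$ be the Taylor polynomial of $G$ at the origin. Taylor's theorem gives $|T|\le CDa^m$ on the cube. By scaling and equivalence of norms on polynomials of degree less than $m$,
$$|c_\alpha|\le CDa^{m-|\alpha|}.$$
The functional $\Lambda$ is a derivative of order $p$ at distance $\delta\ge a$ from the origin. Applying Taylor's theorem to that derivative gives
$$|\Lambda(g)|\le CD\delta^{m-p}=CD\delta^{N+1}.$$

In both cases, (10) implies
$$1\le C\big(a_n\delta_n^{-N}+r_n^{-\sigma(m)}\delta_n\big).$$
The right side tends to $0$, a contradiction. ∎

### 5.2. Proof of Theorem C(b)

The bounded approximation property means that the identity is the pointwise limit of an equicontinuous net of finite-rank operators. We use the obstruction from [Du, V1]: a Fréchet space with this property and a continuous norm is countably normed. The part of that argument we need is included below.

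Let $w_m$ be an $m$-fold primitive of a continuous nowhere differentiable function. Let $\beta_m$ be smooth, positive on $I_m=(\frac1{m+1},\frac1m)$, and zero elsewhere. Choose $\epsilon_m>0$ so small that
$$\phi=\sum_{m\ge1}\epsilon_m\beta_mw_m$$
converges in $C^1[0,1]$. Then $\phi$ is $C^m$ on $I_m$, but is not $C^\infty$ on any interval. Let $K$ be its graph.

If a smooth function $F$ vanishes on $K$, then $\partial_yF=0$ on $K$. Otherwise the implicit function theorem would make $\phi$ smooth on an interval. Differentiating $F(x,\phi(x))=0$ then gives $\partial_xF=0$ on $K$. By induction, all derivatives of $F$ vanish on $K$. Thus all smooth extensions of a given $f\in C^\infty(K)$ have the same derivatives on $K$.

Suppose $(T_\iota)$ is an equicontinuous net of finite-rank operators converging pointwise to the identity. There are $q$, $m\ge q+1$ and $C$ such that, for all $\iota$ and $f$,
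$$\|T_\iota f\|_0\le C\|f\|_q,\qquad\|T_\iota f\|_{q+1}\le C\|f\|_m.\tag{11}$$

Choose $\beta\in C_c^\infty(I_m)$ taking the value $1$ somewhere. Choose smooth $\phi_j$ converging to $\phi$ in $C^m$ near $\operatorname{supp}\beta$. Put
$$F_j(x,y)=\beta(x)(y-\phi_j(x))^{q+1},\qquad f_j=F_j|_K.$$
Multiplying by a fixed cutoff in $y$ shows that $(f_j)$ is Cauchy in $\|\cdot\|_m$. Since $\partial_y^{q+1}F_j=(q+1)!\,\beta$, uniqueness of derivatives on $K$ gives
$$\|f_j\|_{q+1}\ge(q+1)!.\tag{12}$$

Choose positive $t_j\to0$ with $|\phi-\phi_j|\le t_j$ on $\operatorname{supp}\beta$. The function $F_j(x,y)\chi_{t_j}(y-\phi_j(x))$ also extends $f_j$. Its $C^q$ norm is $O(t_j)$, because the $\phi_j$ are bounded in $C^q$ near $\operatorname{supp}\beta$. Hence $\|f_j\|_q\to0$.

Fix $\iota$. By (11), $\|T_\iota f_l\|_0\to0$ as $l\to\infty$. The range of $T_\iota$ is finite-dimensional and $\|\cdot\|_0$ is a norm, so $\|T_\iota f_l\|_{q+1}\to0$ as well. Therefore
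$$\|T_\iota f_j\|_{q+1}\le C\limsup_{l\to\infty}\|f_j-f_l\|_m.$$
Take the limit in $\iota$, and then let $j\to\infty$. We obtain $\|f_j\|_{q+1}\to0$, contradicting (12). ∎

## References

[A] A. Aytuna, On Stein manifolds $M$ for which $\mathcal O(M)$ is isomorphic to $\mathcal O(\Delta^n)$ as Fréchet spaces, *Manuscripta Math.* 62 (1988), 297–315.

[AD] A. Aytuna, P. Djakov, Bohr property of bases in the space of entire functions and its generalizations, arXiv:1201.5607.

[AKT] A. Aytuna, J. Krone, T. Terzioğlu, Complemented infinite type power series subspaces of nuclear Fréchet spaces, *Math. Ann.* 283 (1989), 193–202.

[AS] A. Aytuna, A. Sadullaev, Parabolic Stein manifolds, arXiv:1112.1626.

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, Institut Fourier, 2012.

[Du] E. Dubinsky, Nuclear Fréchet spaces without the bounded approximation property, *Studia Math.* 71 (1981), 85–105.

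[DV] P. Domański, D. Vogt, The space of real-analytic functions has no basis, *Studia Math.* 142 (2000), 187–200.

[F] O. Forster, *Lectures on Riemann Surfaces*, Springer, 1981.

[G1] A. Goncharov, Spaces of Whitney functions with basis, *Math. Nachr.* 220 (2000), 45–57.

[G2] A. Goncharov, On the absence of stability of bases in some Fréchet spaces, *Anal. Math.* 46 (2020), 761–768.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[K] K. Kruse, Extension of vector-valued functions and sequence space representation, arXiv:1808.05182.

[MV] R. Meise, D. Vogt, *Introduction to Functional Analysis*, Clarendon Press, 1997.

[P] S. R. Patel, Closed ideals of $A^\infty$ and a famous problem of Grothendieck, *Rev. Mat. Iberoam.* 27 (2011), 977–995.

[R] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[S] H. H. Schaefer, *Topological Vector Spaces*, Springer, 1971.

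[V1] D. Vogt, An example of a nuclear Fréchet space without the bounded approximation property, *Math. Z.* 182 (1983), 265–267.

[V2] D. Vogt, A nuclear Fréchet space of $C^\infty$-functions which has no basis, *Note Mat.* 25 (2005/06).

[V3] D. Vogt, Restriction spaces of $A^\infty$, *Rev. Mat. Iberoam.* 30 (2014), 65–78.

[W] J. H. Williamson, Compact linear operators in linear topological spaces, *J. London Math. Soc.* 29 (1954), 149–156.

[Z] V. P. Zakharyuta, Spaces of functions of one variable, analytic in open sets and on compacta, *Mat. Sb.* 82(124) (1970), 84–98.

[ZM] N. M. Zobin, B. S. Mityagin, Examples of nuclear linear metric spaces without a basis, *Funct. Anal. Appl.* 8 (1974), 304–313.

[ZSS] V. P. Zakharyuta, O. S. Semiguk, N. I. Skiba, Spaces of analytic functions (isomorphisms, bases), Problem 6.1 in *99 Unsolved Problems in Linear and Complex Analysis*, Zap. Nauchn. Sem. LOMI 81 (1978), 25–28.
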